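\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{ex}[lem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\bH}{\mathbb H}
\newcommand{\B}{\mathbf B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ot}{\otimes}
\newcommand{\hA}{\widehat A}
\newcommand{\hD}{\widehat\Delta}
\newcommand{\hL}{\widehat\Lambda}
\newcommand{\hp}{\widehat\varphi}
\newcommand{\hd}{\widehat\delta}
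\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\spa}{span}

\begin{document}

\title[The Galois correspondence for locally compact quantum groups]
{The Galois correspondence for actions of\\ locally compact quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tomatsu proved that the intermediate subfactors for a minimal action of a compact quantum group correspond to left coideals. We prove this for integrable minimal actions of locally compact quantum groups, and for crossed products by arbitrary strictly outer actions. In particular, if a locally compact group $\Gamma$ acts strictly outerly on a factor $N$, then every von Neumann algebra between $N$ and $N\rtimes\Gamma$ is the crossed product by a closed subgroup. This proves a conjecture of Boutonnet and Brothier. The correspondence holds with coefficients in any von Neumann algebra. In that form it characterizes strict outerness, and it also classifies the homomorphisms between intermediate subfactors that fix $N$ pointwise.
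\end{abstract}

\maketitle

\section{Introduction}

\subsection{Known results}
Izumi, Longo and Popa \cite{ILP} established the Galois correspondence for outer actions of discrete groups, extending work of Choda \cite{Ch}, and for minimal actions of compact groups and compact Kac algebras. Tomatsu \cite{To} extended it to minimal actions of all compact quantum groups on factors with separable predual. By duality, his theorem also covers crossed products by discrete and by compact quantum groups.

For the general case, Enock \cite{En} stated a correspondence between intermediate subfactors and left coideals for regular irreducible inclusions of depth two. However, his proof has a flaw, as noted in the introduction of \cite{To}, and the problem remained open even for groups. Boutonnet and Brothier \cite{BB} conjectured that for every strictly outer action of a locally compact group $\Gamma$ on a factor $N$, the intermediate subfactors of $N\subset N\rtimes\Gamma$ are the crossed products by closed subgroups. To our knowledge, the best previous results on this conjecture are the following.
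\begin{itemize}
\item \emph{Totally disconnected groups.} Boutonnet and Brothier \cite{BB} proved it for semifinite $N$ under an additional outerness hypothesis. Isono \cite[Theorem F]{Is} extended this to $\sigma$-finite factors of any type. Nishihara \cite{Ni} showed, in the separable setting, that the additional hypothesis follows from strict outerness.
\item \emph{Abelian groups acting on $\mathrm{II}_1$ factors.} Houdayer and Marrakchi \cite[Theorem 5.26]{HM} proved it for strictly outer actions with trivial bicentralizer. By \cite[Theorem B]{HM}, this includes all strictly outer flows on $\mathrm{II}_1$ factors.
\end{itemize}

\subsection{New results}
Let $\G=(A,\Delta)$ be a locally compact quantum group with dual $(\hA,\hD)$, and let $\alpha\colon N\to A\ot N$ be a left action. The crossed product $M=\G\ltimes N$ is generated by a copy of $N$ and a copy $j(\hA)$ of $\hA$. It carries the dual action $\beta\colon M\to M\ot\hA$. The action $\alpha$ is \emph{strictly outer} if $N'\cap M=\C1$.

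Let $Q$ be a von Neumann algebra. We call a unital von Neumann subalgebra $B\subset\hA\ot Q$ \emph{invariant} if $(\hD\ot\id)(B)\subset\hA\ot B$. For $Q=\C$, the invariant subalgebras are the \emph{left coideals}. For a unital von Neumann subalgebra $B\subset\hA\ot Q$ and a von Neumann algebra $L$ with $N\ot1\subset L\subset M\ot Q$, put
\begin{align*}
\cM(B)&=\{x\in M\ot Q:(\beta\ot\id)(x)\in M\ot B\},\\
\cL(L)&=\overline{\spa}^{\,\sigma\text{-weak}}\{(\rho\ot\id\ot\id)(\beta\ot\id)(x):x\in L,\ \rho\in M_*\}.
\end{align*}
For $Q=\C$, these formulas make sense for any right action $\beta$, and they are the ones used in \cite{To}.

\begin{mainthm}\label{A}
Let $\alpha$ be a strictly outer action of a locally compact quantum group $\G$ on a factor $N$, let $M=\G\ltimes N$, and let $Q$ be any von Neumann algebra. Then $\cL$ and $\cM$ are mutually inverse lattice isomorphisms between the von Neumann algebras $L$ with $N\ot1\subset L\subset M\ot Q$ and the invariant subalgebras $B\subset\hA\ot Q$. Moreover,
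\[
\cL(L)=(j\ot\id)^{-1}(L),\qquad \cM(B)=(N\ot1)\vee(j\ot\id)(B).
\]
\end{mainthm}

There is no assumption on the type of $N$, and no separability, amenability or regularity assumption. The case $Q=\C$ is the Galois correspondence. The case of trivial $\G$ is the splitting theorem of Ge and Kadison \cite{GK}. Conversely, the conclusion for $Q=\C^2$ forces $\alpha$ to be strictly outer (Proposition \ref{converse}).

The next theorem is the direct extension of Tomatsu's. Let $\beta\colon M\to M\ot L^\infty(\bH)$ be a right action of a locally compact quantum group $\bH$ with left Haar weight $\varphi_\bH$. Following \cite{V1}, $\beta$ is \emph{integrable} if the operator valued weight $(\id\ot\varphi_\bH)\beta$ is semifinite. It is \emph{minimal} if $(M^\beta)'\cap M=\C1$ and the slices $(\rho\ot\id)\beta(x)$ generate $L^\infty(\bH)$.

\begin{mainthm}\label{B}
Let $\beta$ be an integrable minimal right action of a locally compact quantum group $\bH$ on a factor $M$. Assume that $M$ and $L^\infty(\bH)$ have separable preduals.
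\begin{enumerate}
\item The maps $\cL$ and $\cM$ are mutually inverse lattice isomorphisms between the intermediate subfactors of $M^\beta\subset M$ and the left coideals of $L^\infty(\bH)$.
\item Let $L$ be an intermediate subfactor and $B=\cL(L)$. The relation
\[
\beta\circ\pi=(\id\ot\chi)\circ\beta|_L
\]
is a bijection between the normal $*$-homomorphisms $\pi\colon L\to M$ fixing $M^\beta$ pointwise and the unital normal $*$-homomorphisms $\chi\colon B\to L^\infty(\bH)$ with $\Delta_\bH\circ\chi=(\id\ot\chi)\circ\Delta_\bH|_B$.
\end{enumerate}
\end{mainthm}

Every action of a compact quantum group is integrable, so the Galois correspondence of \cite{To} is the compact case of Theorem \ref{B}(1). By the work of Enock, Nest and Vaes (see \cite{V1}), the inclusions in Theorem \ref{B} are the regular irreducible inclusions of depth two. Thus Theorem \ref{B} also establishes, for separable preduals, the correspondence stated in \cite{En}.

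\begin{maincor}\label{Cor}
Let $\Gamma$ be a locally compact group.
\begin{enumerate}
\item The Boutonnet--Brothier conjecture holds. If $\Gamma$ acts strictly outerly on any factor $N$, then $\Gamma_0\mapsto N\rtimes\Gamma_0$ is a bijection from the closed subgroups of $\Gamma$ onto the von Neumann algebras between $N$ and $N\rtimes\Gamma$.
\item Suppose that $\Gamma$ is second countable and that $\beta$ is an integrable minimal action of $\Gamma$ on a factor $M$ with separable predual. Then $\Gamma_0\mapsto M^{\Gamma_0}$ is a bijection from the closed subgroups onto the intermediate subfactors of $M^\Gamma\subset M$. Every normal $*$-homomorphism $M^{\Gamma_0}\to M$ fixing $M^\Gamma$ pointwise is the restriction of some $\beta_g$.
\end{enumerate}
\end{maincor}

\subsection{The method}
The proofs in \cite{ILP,To} use the conditional expectation onto $N$ and the $N$-bimodule structure of $L^2(M)$. In our setting there is only an operator valued weight onto $N$, and it can be infinite on every nonzero positive element of $L$. This happens for $L=N\rtimes\Z\subset N\rtimes\R$. Even with a conditional expectation, $L^2$-approximation alone does not prove membership in $L$, because $L$ need not be invariant under the modular group.

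To overcome the first difficulty, we conjugate $\B(L^2(\G))\ot L$ by the multiplicative unitary, as in the biduality theorem. The resulting algebra still contains $1\ot N$, and it has a dense set of square integrable elements (Section \ref{sec:amp}). To overcome the second, we approximate an element and its adjoint simultaneously, using the standard Gaussian regularization of modular theory (Section \ref{sec:approx}). Strict outerness is used only through a relative commutant computation of Vaes. It implies that, on $L^2(M)$, suitable slices of the dual action are limits of maps $x\mapsto\sum_k a_kxb_k$ with $a_k,b_k\in N$ (Section \ref{sec:slices}).

\section{Preliminaries}

Tensor products of von Neumann algebras are spatial, and inner products are linear in the first variable. We write $\omega_{\xi,\eta}=\langle\,\cdot\,\xi,\eta\rangle$, $\omega_\xi=\omega_{\xi,\xi}$, and $\fn_\psi=\{x:\psi(x^*x)<\infty\}$ for a weight $\psi$. We use modular theory as in \cite{Ta}. We also use the slice map theorem: if $P_0\subset P_2$ is a von Neumann subalgebra, then $z\in P_1\ot P_2$ lies in $P_1\ot P_0$ if and only if $(\rho\ot\id)(z)\in P_0$ for all $\rho\in(P_1)_*$.

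\subsection{Quantum groups}
We use the conventions of \cite{KV1,KV2,V1}. The algebras $A$ and $\hA$ act on $H=L^2(\G)$, and $A\cap\hA=\C1$. The multiplicative unitary $W\in A\ot\hA$ satisfies
\begin{equation}\label{W}
\Delta(a)=W^*(1\ot a)W,\quad \hD(c)=\Sigma W(c\ot1)W^*\Sigma,\quad(\id\ot\hD)(W)=W_{13}W_{12},
\end{equation}
where $\Sigma$ is the flip. The elements $(\id\ot\rho)(W)$, $\rho\in\hA_*$, are $\sigma$-weakly dense in $A$.

Let $\hp$ be the left Haar weight of the dual, $\hL\colon\fn_{\hp}\to H$ its GNS map, and $\hd$ the modular element of the dual. For $c\in\fn_{\hp}$, $\rho\in\hA_*$ and $\eta\in D(\hd^{1/2})$, we have $(\rho\ot\id)\hD(c)\in\fn_{\hp}$ and
\begin{align}
\hL\big((\rho\ot\id)\hD(c)\big)&=(\id\ot\rho)(W)\,\hL(c),\label{GNSW}\\
\hp\big((\id\ot\omega_\eta)\hD(c^*c)\big)&=\|\hd^{1/2}\eta\|^2\,\hp(c^*c).\label{delta}
\end{align}

If $\varepsilon\colon P\to\hA\ot P$ is a left action of $(\hA,\hD)$, then by \cite[Theorem 2.7]{V1},
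\begin{equation}\label{sat}
\varepsilon(P)=\{z\in\hA\ot P:(\id\ot\varepsilon)(z)=(\hD\ot\id)(z)\}.
\end{equation}
Moreover, by \cite[Section 2]{KS},
\begin{equation}\label{nondeg}
\spa\{(\rho\ot\id)\varepsilon(x):\rho\in\hA_*,\ x\in P\}\ \text{ is $\sigma$-weakly dense in }P.
\end{equation}

\subsection{Crossed products and dual weights}\label{sec:cp}
Let $\alpha\colon N\to A\ot N$ be a left action, that is, an injective unital normal $*$-homomorphism with $(\id\ot\alpha)\alpha=(\Delta\ot\id)\alpha$.

Choose normal states on $N$ whose supports are orthogonal and sum to $1$. Their sum $\theta$ is a faithful normal semifinite weight. Let $\cF$ be the directed set of finite sums of these supports. Every $e\in\cF$ satisfies $\theta(e)<\infty$ and is fixed by $\sigma^\theta$, and $\cF$ increases to $1$. We represent $N$ on the GNS space $K$ of $\theta$, with GNS map $\Lambda_\theta$ and modular conjugation $J_\theta$.

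Put $j(c)=c\ot1$ for $c\in\hA$. The crossed product is
\[
M=\alpha(N)\vee j(\hA)\subset\B(H\ot K).
\]
We identify $N$ with $\alpha(N)\subset M$, but we write $\alpha$ explicitly in computations on $H\ot K$. We write the dual action as a right action, so it is the flip of the one in \cite{V1}:
\[
\beta\colon M\to M\ot\hA,\qquad\beta(n)=n\ot1\quad(n\in N),\qquad\beta\circ j=(j\ot\id)\hD .
\]
For $\rho\in M_*$, put $\beta_\rho=(\rho\ot\id)\beta\colon M\to\hA$.

We need the following facts from \cite[Sections 2 and 3]{V1}. The fixed point algebra of $\beta$ is $N$, and $T=(\id\ot\hp)\beta$ is a faithful normal semifinite operator valued weight from $M$ to $N$. The dual weight $\psi=\theta\circ T$ has a GNS map $\Lambda\colon\fn_\psi\to H\ot K$, for the given representation of $M$, such that
\begin{equation}\label{GNS}
\Lambda\big(j(c)\alpha(n)\big)=\hL(c)\ot\Lambda_\theta(n)\qquad(c\in\fn_{\hp},\ n\in\fn_\theta).
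\end{equation}
In particular,
\begin{equation}\label{eje}
\psi\big(e\,j(c^*c)\,e\big)=\theta(e)\,\hp(c^*c)\qquad(e\in\cF,\ c\in\fn_{\hp}).
\end{equation}

The modular group $\sigma=\sigma^\psi$ restricts to $\sigma^\theta$ on $N$. There is a one-parameter group $\kappa$ of automorphisms of $\hA$ such that
\begin{equation}\label{kappa}
\beta\circ\sigma_s=(\sigma_s\ot\kappa_s)\circ\beta,\qquad\hD\circ\kappa_s=(\kappa_s\ot\kappa_s)\circ\hD .
\end{equation}
This is \cite[Propositions 2.4 and 2.5]{V1} applied to the dual action. Explicitly, $\kappa_s=\Ad(\hd^{-is})\circ\widehat\tau_{-s}$, where $\widehat\tau$ is the scaling group. By \eqref{kappa}, the unital normal embeddings
\[
j_s=\sigma_s\circ j\circ\kappa_{-s}\colon\hA\to M\qquad(s\in\R)
\]
satisfy
\begin{equation}\label{js}
\beta\circ j_s=(j_s\ot\id)\hD .
\end{equation}

\section{An approximation lemma}\label{sec:approx}

In this section, $M$ is any von Neumann algebra with a faithful normal semifinite weight $\psi$. We represent $M$ on the GNS space $\cH$, with GNS map $\Lambda$. Let $S=J\nabla^{1/2}$ be the Tomita operator, let $\sigma$ be the modular group, and put $\gamma_s=\Ad\nabla^{is}$ on $\B(\cH)$.

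For a normal completely bounded map $\Phi\colon M\to M$, put
\[
\Phi^\sharp(x)=\Phi(x^*)^*,\qquad\Phi_s=\sigma_s\circ\Phi\circ\sigma_{-s}.
\]
We call $\Phi$ \emph{admissible} if $\Phi$ and $\Phi^\sharp$ preserve $\fn_\psi$ and there are $t_\Phi,t_{\Phi^\sharp}\in\B(\cH)$ with
\[
t_\Phi\Lambda(x)=\Lambda(\Phi(x)),\qquad t_{\Phi^\sharp}\Lambda(x)=\Lambda(\Phi^\sharp(x))\qquad(x\in\fn_\psi).
\]
The admissible maps form an algebra under composition, and $\Phi\mapsto t_\Phi$ is a homomorphism. Put $t'_\Phi=Jt_{\Phi^\sharp}J$. If $\Phi$ is admissible, then so is $\Phi_s$, and
\begin{equation}\label{cov}
t_{\Phi_s}=\gamma_s(t_\Phi),\qquad t'_{\Phi_s}=\gamma_s(t'_\Phi).
\end{equation}
A linear space $\cE$ of admissible maps is \emph{modular} if $\Phi_s\in\cE$ for all $\Phi\in\cE$ and $s\in\R$. We write $[\cE]$ for the $\sigma$-weak closure of $\{t_\Phi:\Phi\in\cE\}$ in $\B(\cH)$.

Let $E$ be a Hilbert space. We call $X\in\B(E)\ot M$ \emph{square integrable} if the vectors $\zeta\in E$ with
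\begin{equation}\label{sq}
\psi\big((\omega_\zeta\ot\id)(X^*X+XX^*)\big)<\infty
\end{equation}
span a dense subspace of $E$.

\begin{lem}\label{approx}
Let $\cE$ be a modular space of admissible maps, and let $\Psi$ be an admissible map with $t_\Psi\in[\cE]$. Let $P\subset\B(E)\ot M$ be a unital von Neumann subalgebra, and let $X\in\B(E)\ot M$ be square integrable. If $(\id\ot\Phi)(X)\in P$ for all $\Phi\in\cE$, then $(\id\ot\Psi)(X)\in P$.
\end{lem}

Note that $P$ is not assumed to be invariant under $\id\ot\sigma_s$.

\begin{proof}
\emph{Step 1: a Gaussian identity.} For $r>0$ and $z\in\C$, put $h_r(z)=(r/\pi)^{1/2}\exp(-rz^2)$. We claim that every admissible $\Phi$ satisfies
\begin{equation}\label{gauss}
\int_\R h_r(s)\,\gamma_s(t'_\Phi)\,ds=\int_\R h_r(s+i/2)\,\gamma_s(t_\Phi)\,ds ,
\end{equation}
where the integrals are $\sigma$-weak.

For $x\in\fn_\psi\cap\fn_\psi^*$, we have $\Phi(x)\in\fn_\psi\cap\fn_\psi^*$ and $St_\Phi\Lambda(x)=t_{\Phi^\sharp}S\Lambda(x)$. These vectors $\Lambda(x)$ form a core for $S$, so $t'_\Phi\nabla^{1/2}\subset\nabla^{1/2}t_\Phi$. Let $\xi,\eta\in\cH$ have compact spectral support for $\log\nabla$. The function $F(z)=\langle t_\Phi\nabla^{-iz}\xi,\nabla^{-i\bar z}\eta\rangle$ is entire and bounded on horizontal strips. For $s\in\R$,
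\[
F(s)=\langle\gamma_s(t_\Phi)\xi,\eta\rangle,\qquad F(s-i/2)=\langle\gamma_s(t'_\Phi)\xi,\eta\rangle .
\]
Cauchy's theorem gives $\int h_r(s)F(s-i/2)\,ds=\int h_r(s+i/2)F(s)\,ds$. This proves \eqref{gauss}.

\emph{Step 2: commutators.} Fix $Y\in P'\subset\B(E\ot\cH)$, vectors $\zeta_1,\zeta_2$ satisfying \eqref{sq}, and $d_1,d_2\in\fn_\psi$. Put $\xi_k=\zeta_k\ot J\Lambda(d_k)$ for $k=1,2$. For admissible $\Phi$, define
\[
m(\Phi)=\big\langle[Y,(\id\ot\Phi)(X)]\,\xi_1,\xi_2\big\rangle .
\]
Let $(\epsilon_l)$ be an orthonormal basis of $E$, and put
\[
x_l=(\omega_{\zeta_1,\epsilon_l}\ot\id)(X),\qquad y_l=(\omega_{\zeta_2,\epsilon_l}\ot\id)(X^*).
\]
Then $\sum_lx_l^*x_l=(\omega_{\zeta_1}\ot\id)(X^*X)$ and $\sum_ly_l^*y_l=(\omega_{\zeta_2}\ot\id)(XX^*)$. By \eqref{sq}, the sums
\[
v_1=\sum_l\epsilon_l\ot\Lambda(x_l),\qquad v_2=\sum_l\epsilon_l\ot\Lambda(y_l)
\]
define vectors in $E\ot\cH$. The standard identity $xJ\Lambda(d)=JdJ\Lambda(x)$ for $x,d\in\fn_\psi$ gives
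\begin{align*}
(\id\ot\Phi)(X)\,\xi_1&=\sum_l\epsilon_l\ot\Phi(x_l)J\Lambda(d_1)=(1\ot Jd_1J\,t_\Phi)v_1,\\
(\id\ot\Phi)(X)^*\xi_2&=\sum_l\epsilon_l\ot\Phi^\sharp(y_l)J\Lambda(d_2)=(1\ot Jd_2t'_\Phi J)v_2 .
\end{align*}
Hence
\begin{equation}\label{m}
m(\Phi)=f(t_\Phi)-g(t'_\Phi),
\end{equation}
where
\[
f(t)=\langle Y(1\ot Jd_1J\,t)v_1,\xi_2\rangle,\qquad g(t)=\langle Y\xi_1,(1\ot Jd_2tJ)v_2\rangle .
\]
Both $f$ and $g$ are normal linear functionals on $\B(\cH)$, and they do not depend on $\Phi$.

\emph{Step 3: conclusion.} The Bochner integral
\[
f_r=\int_\R\big(h_r(s)\,f\circ\gamma_s-h_r(s+i/2)\,g\circ\gamma_s\big)\,ds
\]
defines an element of $\B(\cH)_*$. By \eqref{cov}, \eqref{gauss} and \eqref{m},
\[
f_r(t_\Phi)=\int_\R h_r(s)\,m(\Phi_s)\,ds\qquad\text{for every admissible }\Phi .
\]
If $\Phi\in\cE$, then $\Phi_s\in\cE$, so $m(\Phi_s)=0$ for all $s$. Thus the normal functional $f_r$ vanishes on $[\cE]$. In particular, $\int h_r(s)m(\Psi_s)\,ds=0$ for all $r>0$. The function $s\mapsto m(\Psi_s)$ is bounded and continuous by \eqref{cov} and \eqref{m}. Letting $r\to\infty$ gives $m(\Psi)=0$.

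The vectors $\xi_1,\xi_2$ range over a total subset of $E\ot\cH$. So $(\id\ot\Psi)(X)$ commutes with every $Y\in P'$, and therefore lies in $P$.
\end{proof}

\section{Amplifying an intermediate algebra}\label{sec:amp}

We return to the setting of Section \ref{sec:cp} and fix a von Neumann algebra $Q\subset\B(K_Q)$. Strict outerness is not needed in this section.

From now on, when one of the maps $j_s$, $\beta$, $\beta_\rho$, $\hD$, or an admissible map, is applied to an element of a tensor product with $\B(H)$ or $Q$, it acts as the identity on those factors. Likewise, we omit the trivial $Q$-leg of an operator and write $N$ for $N\ot1\subset M\ot Q$. Square integrability in $\B(H)\ot M\ot Q$ refers to the dual weight $\psi$ and to $E=H\ot K_Q$.

Put $w=(\id\ot j)(W)\in A\ot M$. For a von Neumann algebra $L$ with $N\subset L\subset M\ot Q$ and a unital von Neumann subalgebra $B\subset\hA\ot Q$, define
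\begin{align*}
\wt L&=w(\B(H)\ot L)w^*\subset\B(H)\ot M\ot Q,\\
\wt B&=W(\B(H)\ot B)W^*\subset\B(H)\ot\hA\ot Q .
\end{align*}

\begin{lem}\label{amp}
For $L$ and $B$ as above, the following hold.
\begin{enumerate}
\item $1\ot N\subset\wt L$.
\item The square integrable elements of $\wt L$ are $\sigma$-weakly dense in $\wt L$.
\item $\beta(L)\subset M\ot B$ if and only if $\beta_\rho(\wt L)\subset\wt B$ for all $\rho\in M_*$.
\item Let $s\in\R$ and $B_s=\{b\in\hA\ot Q:j_s(b)\in L\}$. An element $Z\in\B(H)\ot\hA\ot Q$ satisfies $j_s(Z)\in\wt L$ if and only if $Z\in\wt{B_s}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $n\in N$ we have, on $H\ot H\ot K$,
\begin{equation}\label{wnw}
w^*(1\ot\alpha(n))w=(\Delta\ot\id)\alpha(n)=(\id\ot\alpha)\alpha(n)\in A\ot\alpha(N).
\end{equation}
This element belongs to $\B(H)\ot L$.

(2) For a contraction $k\in\fn_{\hp}$ and $e\in\cF$, put $u=w(k\ot1)w^*(1\ot e)$. By (1), $u$ is a contraction in $\wt L$. By \eqref{W},
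\[
(\omega_\eta\ot\id)(u^*u)=e\,j\big((\id\ot\omega_\eta)\hD(k^*k)\big)\,e\qquad(\eta\in H).
\]
For $\eta\in D(\hd^{1/2})$, equations \eqref{delta} and \eqref{eje} therefore give
\[
\psi\big((\omega_\eta\ot\id)(u^*u)\big)=\theta(e)\,\|\hd^{1/2}\eta\|^2\,\hp(k^*k)<\infty .
\]
Let $X\in\wt L$ and $X_0=u^*Xu\in\wt L$. Then $X_0^*X_0+X_0X_0^*\le2\|X\|^2u^*u$. So $X_0$ satisfies \eqref{sq} for all $\zeta=\eta\ot\eta'$ with $\eta\in D(\hd^{1/2})$ and $\eta'\in K_Q$, and it is square integrable. Now let $e$ increase to $1$, and let $k$ run through positive contractions in $\fn_{\hp}$ converging strongly to $1$. Then $X_0\to X$ $\sigma$-weakly.

Before proving (3) and (4), put $w_s=(\id\ot j_s)(W)$, so that $w_0=w$. By \eqref{W} and \eqref{js},
\begin{equation}\label{betaw}
(\id\ot\beta)(w_s)=W_{13}\,(w_s)_{12}\quad\text{in }\B(H)\ot M\ot\hA .
\end{equation}

(3) For $z\in\B(H)\ot L$ and $\rho\in M_*$, equation \eqref{betaw} gives
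\[
\beta_\rho(wzw^*)=W\,\Big((\id\ot\rho\ot\id\ot\id)\big(w_{12}\,\beta(z)\,w_{12}^*\big)\Big)\,W^* .
\]
By the slice map theorem, this lies in $\wt B$ for all $\rho$ if and only if $w_{12}\beta(z)w_{12}^*\in\B(H)\ot M\ot B$. The latter algebra contains the unitary $w_{12}$, so the condition is equivalent to $\beta(z)\in\B(H)\ot M\ot B$. This holds for all $z\in\B(H)\ot L$ if and only if $\beta(L)\subset M\ot B$.

(4) By \eqref{betaw}, the unitary $w^*w_s$ is fixed by $\id\ot\beta$. Hence it lies in $\B(H)\ot N\subset\B(H)\ot L$, and $\wt L=w_s(\B(H)\ot L)w_s^*$. Write $Z=WZ_0W^*$. Then $j_s(Z)=w_sj_s(Z_0)w_s^*$, which lies in $\wt L$ if and only if $j_s(Z_0)\in\B(H)\ot L$. Slicing the first leg shows that this is equivalent to $Z_0\in\B(H)\ot B_s$.
\end{proof}

\section{Two spaces of admissible maps}\label{sec:slices}

In this section and the next, $\alpha$ is strictly outer. Admissibility refers to the dual weight $\psi$, with $\cH=H\ot K$.

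Let $a,b\in N$ be entire analytic for $\sigma^\theta$, and hence for $\sigma$. The map $\Theta_{a,b}(x)=axb$ on $M$ is admissible, because right multiplication by an entire analytic element preserves $\fn_\psi$ and is bounded for the GNS norm, and $\Theta_{a,b}^\sharp=\Theta_{b^*,a^*}$. By \eqref{GNS},
\begin{equation}\label{tab}
t_{\Theta_{a,b}}=\alpha(a)\big(1\ot J_\theta\,\sigma^\theta_{i/2}(b)^*J_\theta\big).
\end{equation}
Let $\cE_0$ be the linear span of these maps. It is a unital algebra. It is modular, since $(\Theta_{a,b})_s=\Theta_{\sigma_s(a),\sigma_s(b)}$.

\begin{lem}\label{E0}
We have $[\cE_0]=A\ot\B(K)$. In particular, $A\ot\B(K)$ is invariant under every $\gamma_s$.
\end{lem}

\begin{proof}
By \eqref{tab}, the operators $t_\Phi$ with $\Phi\in\cE_0$ form a unital $*$-algebra that generates $\alpha(N)\vee(1\ot N')$. So it suffices to show that
\[
\alpha(N)'\cap(\B(H)\ot N)=A'\ot1 .
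\]
This is proved in \cite[Section 2]{V2}. We repeat Vaes's argument to show that it needs no separability.

The inclusion $\supset$ is clear. Let $z$ belong to the left hand side. By \eqref{wnw}, the element $w(\id\ot\alpha)(z)w^*$ of $\B(H)\ot M$ commutes with $1\ot\alpha(N)$. By strict outerness, it equals $a\ot1\ot1$ for some $a\in\B(H)$. Thus
\[
(\id\ot\alpha)(z)=W^*(a\ot1)W\ot1\in(\B(H)\ot A\ot N)\cap(\B(H)\ot\hA\ot1).
\]
Since $A\cap\hA=\C1$, there is $b\in\B(H)$ with $z=b\ot1$ and $W^*(a\ot1)W=b\ot1$. Applying $\id\ot\hD$ to the last equation and using \eqref{W} gives $W_{12}^*(b\ot1\ot1)W_{12}=b\ot1\ot1$. Hence $b\in A'$.

The last assertion follows from \eqref{cov}, since $\cE_0$ is modular.
\end{proof}

Let $\Omega$ be the set of $\omega\in M_*^+$ such that $\omega|_N\le C\theta$ for some constant $C$. In any normal representation of $N$, the $\theta$-bounded vectors form a dense subspace \cite{Co}. In the representation on $H\ot K$, their vector functionals belong to $\Omega$. By polarization, $\spa\Omega$ is therefore norm dense in $M_*$.

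For $\omega\in\Omega$ and $e\in\cF$, define a normal completely positive map
\[
\Phi^{\omega,e}\colon M\to M,\qquad\Phi^{\omega,e}(x)=e\,j(\beta_\omega(x))\,e .
\]
By \eqref{kappa},
\begin{equation}\label{Phis}
(\Phi^{\omega,e})_s(x)=e\,j_s\big(\beta_{\omega\circ\sigma_{-s}}(x)\big)\,e .
\end{equation}

\begin{lem}\label{slice}
Each $\Phi^{\omega,e}$ is admissible, and $t_{(\Phi^{\omega,e})_s}\in A\ot\B(K)$ for all $s\in\R$.
\end{lem}

\begin{proof}
Write $\Phi=\Phi^{\omega,e}$ and suppose that $\omega|_N\le C\theta$. Let $x\in\fn_\psi$ and $c=\beta_\omega(x)$. The Schwarz inequality gives $c^*c\le\|\omega\|\,\beta_\omega(x^*x)$, so
\[
\hp(c^*c)\le\|\omega\|\,\omega(T(x^*x))\le C\|\omega\|\,\psi(x^*x).
\]
Since $\Phi(x)^*\Phi(x)\le e\,j(c^*c)\,e$, equation \eqref{eje} yields
\[
\psi(\Phi(x)^*\Phi(x))\le C\|\omega\|\,\theta(e)\,\psi(x^*x).
\]
As $\Phi^\sharp=\Phi$, the map $\Phi$ is admissible.

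For $n\in\fn_\theta$, define $\rho_{\omega,n}\in\hA_*$ by $\rho_{\omega,n}(d)=\omega(j(d)\alpha(n))$. Then
\[
\beta_\omega\big(j(d)\alpha(n)\big)=(\rho_{\omega,n}\ot\id)\hD(d)\qquad(d\in\hA).
\]
By \eqref{GNSW} and \eqref{GNS}, we obtain
\begin{equation}\label{tPhi}
t_\Phi\big(\xi\ot\Lambda_\theta(n)\big)=\alpha(e)\big((\id\ot\rho_{\omega,n})(W)\xi\ot\Lambda_\theta(e)\big)
\end{equation}
for $\xi\in\hL(\fn_{\hp})$, and then by continuity for all $\xi\in H$. Here $\alpha(e)\in A\ot N$ and $(\id\ot\rho_{\omega,n})(W)\in A$. So $t_\Phi$ commutes with $A'\ot1$, that is, $t_\Phi\in A\ot\B(K)$. By \eqref{cov} and Lemma \ref{E0}, the same holds for $t_{\Phi_s}$.
\end{proof}

Define
\[
\cE_1=\spa\big\{\Theta\circ(\Phi^{\omega,e})_s\circ\Theta':\ \Theta,\Theta'\in\cE_0,\ \omega\in\Omega,\ e\in\cF,\ s\in\R\big\}.
\]
This is a modular space of admissible maps.

\begin{lem}\label{E1}
We have $1\in[\cE_1]$.
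\end{lem}

\begin{proof}
By Lemmas \ref{E0} and \ref{slice}, $[\cE_1]$ is a $\sigma$-weakly closed two-sided ideal of $A\ot\B(K)$. Hence $[\cE_1]=A(1-p)\ot\B(K)$ for a central projection $p\in A$. We show that $p=0$.

Since $(p\ot1)t_{\Phi^{\omega,e}}=0$, equation \eqref{tPhi} gives
\[
\alpha(e)\big(p\,(\id\ot\rho_{\omega,n})(W)\xi\ot\Lambda_\theta(e)\big)=0
\]
for all $\omega\in\Omega$, $n\in\fn_\theta$, $e\in\cF$ and $\xi\in H$. The functionals $\rho_{\omega,n}$ separate the points of $\hA$, because $\Omega$ separates the points of $M$ and $\cF\subset\fn_\theta$ increases to $1$. So they span a norm dense subspace of $\hA_*$, and the vectors $(\id\ot\rho_{\omega,n})(W)\xi$ are total in $H$. It follows that
\[
\alpha(e)\big(p\xi\ot\Lambda_\theta(e)\big)=0\qquad(\xi\in H,\ e\in\cF).
\]
Fix a nonzero $e_0\in\cF$. For $e\ge e_0$, apply $1\ot J_\theta e_0J_\theta$, which commutes with $\alpha(e)$. This gives $\alpha(e)(p\xi\ot\Lambda_\theta(e_0))=0$. Letting $e$ increase to $1$, we get $p\xi=0$ for all $\xi\in H$.
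\end{proof}

\section{Proof of Theorem \ref{A}}

Let $N\subset L\subset M\ot Q$, and let $B$ be the von Neumann algebra generated by $\cL(L)$. By the slice map theorem, $B$ is the smallest von Neumann subalgebra of $\hA\ot Q$ with $\beta(L)\subset M\ot B$. It is invariant, because for $x\in L$ and $\rho\in M_*$,
\[
\hD(\beta_\rho(x))=(\beta_\rho\ot\id_{\hA\ot Q})(\beta(x))\in\hA\ot B .
\]

\emph{Step 1: $j_s(B)\subset L$ for every $s\in\R$.}
Let $X\in\wt L$ be square integrable. By Lemma \ref{amp}(1), $\Theta(X)\in\wt L$ for all $\Theta\in\cE_0$. By Lemmas \ref{E0} and \ref{slice}, we can apply Lemma \ref{approx} with $\cE=\cE_0$, $\Psi=(\Phi^{\omega,e})_s$ and $P=\wt L$. In view of \eqref{Phis}, this gives
\[
(1\ot e)\,j_s\big(\beta_{\omega\circ\sigma_{-s}}(X)\big)\,(1\ot e)\in\wt L\qquad(\omega\in\Omega,\ e\in\cF).
\]
Let $e$ increase to $1$, and use the norm density of $\spa\Omega$ in $M_*$. We obtain $j_s(\beta_\rho(X))\in\wt L$ for all $\rho\in M_*$. By Lemma \ref{amp}(2) and normality, this holds for every $X\in\wt L$.

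Put $B_s=j_s^{-1}(L)$. Lemma \ref{amp}(4) now gives $\beta_\rho(\wt L)\subset\wt{B_s}$ for all $\rho$, and Lemma \ref{amp}(3) gives $\beta(L)\subset M\ot B_s$. By the minimality of $B$, we conclude that $B\subset B_s$.

\emph{Step 2: $L=\cM(B)$.}
Put $L_1=\cM(B)$. This is a von Neumann algebra containing $L$. By Lemma \ref{amp}(3) applied to $L_1$, we have $\beta_\rho(\wt{L_1})\subset\wt B$ for all $\rho\in M_*$. By Step 1 and Lemma \ref{amp}(4), we have $j_s(\wt B)\subset\wt L$ for all $s$. Hence \eqref{Phis} and Lemma \ref{amp}(1) show that every $(\Phi^{\omega,e})_s$ maps $\wt{L_1}$ into $\wt L$. The maps in $\cE_0$ preserve both $\wt{L_1}$ and $\wt L$. Therefore
\[
\Phi(\wt{L_1})\subset\wt L\qquad\text{for all }\Phi\in\cE_1 .
\]
By Lemma \ref{E1}, we can apply Lemma \ref{approx} with $\cE=\cE_1$, $\Psi=\id_M$ and $P=\wt L$. It shows that every square integrable element of $\wt{L_1}$ lies in $\wt L$. By Lemma \ref{amp}(2), $\wt{L_1}\subset\wt L$. Conjugating by $w^*$ gives $L_1\subset L$.

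\emph{Step 3: $j^{-1}(\cM(D))=D$ for every invariant subalgebra $D\subset\hA\ot Q$.}
Let $b\in\hA\ot Q$. Since $\beta\circ j=(j\ot\id)\hD$, we have $j(b)\in\cM(D)$ if and only if $\hD(b)\in\hA\ot D$. This holds when $b\in D$. Conversely, suppose that $z=\hD(b)\in\hA\ot D$. The restriction $\varepsilon=\hD|_D$ is a left action on $D$, and by coassociativity $z$ satisfies the equation in \eqref{sat}. So $z=\hD(b')$ for some $b'\in D$. As $\hD$ is injective, $b=b'\in D$.

\emph{Step 4: conclusion.}
By Step 2, the map $\cM$ from invariant subalgebras to intermediate algebras is surjective. By Step 3, it is injective, with inverse $L\mapsto j^{-1}(L)$. Both maps preserve inclusions, so they are lattice isomorphisms.

For $L$ and $B$ as above, we now know that $B=j^{-1}(L)$. Hence $\cL(L)$ contains the elements
\[
\beta_\rho(j(b))=\big((\rho\circ j)\ot\id\big)\hD(b)\qquad(b\in B,\ \rho\in M_*).
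\]
Every normal functional on $\hA$ has the form $\rho\circ j$. By \eqref{nondeg}, these elements span a $\sigma$-weakly dense subspace of $B$. Thus $\cL(L)=B=j^{-1}(L)$.

Finally, let $D$ be invariant and put $L_0=N\vee j(D)\subset\cM(D)$. Then
\[
D\subset j^{-1}(L_0)\subset j^{-1}(\cM(D))=D .
\]
So $j^{-1}(L_0)=D$, and therefore $L_0=\cM(D)$. This proves Theorem \ref{A}. \qed

\section{Homomorphisms, fixed point algebras and groups}

Applying Theorem \ref{A} to graphs classifies the homomorphisms that fix $N$.

\begin{prop}\label{hom}
Let $\alpha$ be strictly outer, let $N\subset L\subset M=\G\ltimes N$, and let $B=\cL(L)$. The relation
\begin{equation}\label{pichi}
\beta\circ\pi=(\id\ot\chi)\circ\beta|_L
\end{equation}
is a bijection between the normal $*$-homomorphisms $\pi\colon L\to M$ fixing $N$ pointwise and the unital normal $*$-homomorphisms $\chi\colon B\to\hA$ with $\hD\circ\chi=(\id\ot\chi)\circ\hD|_B$.
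\end{prop}

\begin{proof}
In \eqref{pichi}, $\chi$ determines $\pi$ because $\beta$ is injective, and $\pi$ determines $\chi$ because $B=\cL(L)$. It remains to prove existence in both directions. We use Theorem \ref{A} with $Q=\C^2$.

Given $\pi$, its graph $L_\pi=\{(x,\pi(x)):x\in L\}$ is a von Neumann algebra between $N\ot1$ and $M\ot\C^2=M\oplus M$. Theorem \ref{A} gives $j(\cL(L_\pi))\subset L_\pi$. This means that
\[
\pi\big(j(\beta_\rho(x))\big)=j\big(\beta_\rho(\pi(x))\big)\qquad(x\in L,\ \rho\in M_*).
\]
Hence $\pi(j(B))\subset j(\hA)$, and $\chi=j^{-1}\circ\pi\circ j|_B$ satisfies \eqref{pichi}. Evaluating \eqref{pichi} on $j(B)$ gives $\hD\circ\chi=(\id\ot\chi)\circ\hD|_B$.

Given $\chi$, its graph $D\subset\hA\oplus\hA$ is an invariant subalgebra, and
\[
\cM(D)=\{(x,y)\in L\oplus M:\beta(y)=(\id\ot\chi)\beta(x)\}.
\]
The first coordinate projection is injective on $\cM(D)$. Since $\cM(D)=(N\ot1)\vee j(D)$, its image is $N\vee j(B)=L$. So $\cM(D)$ is the graph of a normal $*$-homomorphism $\pi\colon L\to M$, which fixes $N$ and satisfies \eqref{pichi}.
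\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We first stabilize, as in \cite{To}. The action $\id\ot\beta$ on $\B(\ell^2)\ot M$ is integrable and minimal, with fixed point algebra $\B(\ell^2)\ot M^\beta$. Its intermediate subfactors are exactly the algebras $\B(\ell^2)\ot L$ with $M^\beta\subset L\subset M$. The normal homomorphisms on them that fix $\B(\ell^2)\ot M^\beta$ are exactly the maps $\id\ot\pi$ with $\pi$ as in (2). These identifications respect $\cL$, $\cM$ and the relation in (2). So we may assume that $M^\beta$ is infinite.

By \cite[Proposition 6.4]{V1}, in the separable setting an integrable minimal action with infinite fixed point algebra is a dual action. Thus $(M,\beta)$ is isomorphic to $\G\ltimes M^\beta$ with its dual action, for some action of the quantum group $\G$ whose dual is $\bH$. This action is strictly outer because $(M^\beta)'\cap M=\C1$. Now apply Theorem \ref{A} with $Q=\C$, and Proposition \ref{hom}.
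\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
We use the theorem of Takesaki and Tatsuuma \cite{TT}. It states that the left coideals of the group von Neumann algebra of $\Gamma$ are the algebras $\lambda(\Gamma_0)''$, and that those of $L^\infty(\Gamma)$ are the algebras $L^\infty(\Gamma/\Gamma_0)$. In both cases $\Gamma_0$ is a uniquely determined closed subgroup.

(1) Here $\hA=\lambda(\Gamma)''$ and $N\vee j(\lambda(\Gamma_0)'')=N\rtimes\Gamma_0$. Apply Theorem \ref{A} with $Q=\C$.

(2) Here $\beta(x)$ is the function $h\mapsto\beta_h(x)$, so $\cM(L^\infty(\Gamma/\Gamma_0))=M^{\Gamma_0}$. Theorem \ref{B}(1) gives the first assertion.

By Theorem \ref{B}(2), a homomorphism $\pi$ as in the statement corresponds to a unital normal $*$-homomorphism $\chi\colon L^\infty(\Gamma/\Gamma_0)\to L^\infty(\Gamma)$ that commutes with left translations. Left translation is norm continuous on $C_0(\Gamma/\Gamma_0)$, so $\chi$ maps this algebra into the bounded continuous functions. Evaluating $\chi(f)$ at the identity defines a character of $C_0(\Gamma/\Gamma_0)$. This character is nonzero, since otherwise equivariance and normality would give $\chi=0$. So it is evaluation at some coset $g\Gamma_0$. By equivariance, $\chi(f)(h)=f(hg\Gamma_0)$ for $f\in C_0(\Gamma/\Gamma_0)$, and by normality this formula holds for all $f\in L^\infty(\Gamma/\Gamma_0)$. The restriction of $\beta_g$ to $M^{\Gamma_0}$ corresponds to the same $\chi$, so it equals $\pi$.
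\end{proof}

\begin{ex}
Let $M$ be a type $\mathrm{III}_1$ factor with separable predual, and let $M=N\rtimes\R$ be its continuous decomposition. Thus $N$ is a $\mathrm{II}_\infty$ factor and the flow at time $s$ scales its trace by $e^{-s}$. By the relative commutant theorem of Connes and Takesaki \cite{CT}, $N'\cap M=\C1$. By Corollary \ref{Cor}(1), the von Neumann algebras strictly between $N$ and $M$ are the factors $N\rtimes r\Z$ with $r>0$. The factor $N\rtimes r\Z$ has type $\mathrm{III}_\lambda$ with $\lambda=e^{-r}$. So there is exactly one such intermediate subfactor of each type $\mathrm{III}_\lambda$, $0<\lambda<1$, and there are no others.
\end{ex}

\section{Sharpness}

\begin{prop}\label{converse}
Let $\alpha$ be any action of $\G$ on a von Neumann algebra $N$, and let $M=\G\ltimes N$. If the conclusion of Theorem \ref{A} holds for $Q=\C^2$, then $N'\cap M=\C1$.
\end{prop}

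\begin{proof}
Let $p\in N'\cap M$ be a nonzero projection. The von Neumann algebra
\[
L=\{(n_1p+n_2(1-p),\,n_2):n_1,n_2\in N\}\subset M\oplus M
\]
contains $N\ot1$, and $L\cap(M\oplus0)=Np\oplus0$. Put $D=j^{-1}(Np)$. This is a $\sigma$-weakly closed $*$-subalgebra of $\hA$, possibly without $1$.

The inclusion $j(\cL(L))\subset L$, applied to the slices of elements of $Np\oplus0$, gives $\beta(Np)\subset M\ot D$. Hence $D\ne0$ and $\hD(D)\subset\hA\ot D$. The unit $q$ of $D$ is thus a nonzero projection with $\hD(q)\le1\ot q$. By \cite[Lemma 6.4]{KV1}, such a projection equals $1$. So $1\in Np$, and $p=1$.
\end{proof}

\begin{rem}
Integrability cannot be omitted from Theorem \ref{B}. Restrict a minimal action of the circle group on $M$ to a dense copy of $\Z$. The restriction is a minimal action of $\Z$. The subgroup $2\Z$ is also dense in the circle, so $M^{2\Z}=M^{\Z}$, and $\cM$ is not injective.
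\end{rem}

\begin{rem}
In the introduction of \cite{BB}, it is asked whether every intermediate subfactor of $N\subset\G\ltimes N$, for a strictly outer action, is globally invariant under the dual action. Theorem \ref{A} determines exactly when this happens. Let $B=\cL(L)$. Since $B=j^{-1}(L)$ and $L=N\vee j(B)$, we have $\beta(L)\subset L\ot\hA$ if and only if $\hD(B)\subset B\ot\hA$. So all intermediate subfactors are globally invariant if and only if every left coideal of $\hA$ is also a right coideal. This holds when $\G$ is a group. It already fails for $\hA=C(S_3)$, because of the left coideal $C(S_3/S_2)$.
\end{rem}

\begin{thebibliography}{KV2}

\bibitem[BB]{BB} R. Boutonnet and A. Brothier, \emph{Crossed-products by locally compact groups: intermediate subfactors}, J. Operator Theory \textbf{79} (2018), 101--137.

\bibitem[Ch]{Ch} H. Choda, \emph{A Galois correspondence in a von Neumann algebra}, T\^ohoku Math. J. \textbf{30} (1978), 491--504.

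\bibitem[Co]{Co} A. Connes, \emph{On the spatial theory of von Neumann algebras}, J. Funct. Anal. \textbf{35} (1980), 153--164.

\bibitem[CT]{CT} A. Connes and M. Takesaki, \emph{The flow of weights on factors of type III}, T\^ohoku Math. J. \textbf{29} (1977), 473--575.

\bibitem[En]{En} M. Enock, \emph{Sous-facteurs interm\'ediaires et groupes quantiques mesur\'es}, J. Operator Theory \textbf{42} (1999), 305--330.

\bibitem[GK]{GK} L. Ge and R. Kadison, \emph{On tensor products of von Neumann algebras}, Invent. Math. \textbf{123} (1996), 453--466.

\bibitem[HM]{HM} C. Houdayer and A. Marrakchi, \emph{The classification of flows on $\mathrm{II}_1$ factors and Connes' bicentralizer problem}, arXiv:2609.11462.

\bibitem[Is]{Is} Y. Isono, \emph{Weak relative Dixmier property and Popa's intertwining technique for type III subfactors}, arXiv:2508.17592.

\bibitem[ILP]{ILP} M. Izumi, R. Longo and S. Popa, \emph{A Galois correspondence for compact groups of automorphisms of von Neumann algebras with a generalization to Kac algebras}, J. Funct. Anal. \textbf{155} (1998), 25--63.

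\bibitem[KS]{KS} P. Kasprzak and P. M. So{\l}tan, \emph{Quantum groups with projection on von Neumann algebra level}, J. Math. Anal. Appl. \textbf{427} (2015), 289--306.

\bibitem[KV1]{KV1} J. Kustermans and S. Vaes, \emph{Locally compact quantum groups}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{33} (2000), 837--934.

\bibitem[KV2]{KV2} J. Kustermans and S. Vaes, \emph{Locally compact quantum groups in the von Neumann algebraic setting}, Math. Scand. \textbf{92} (2003), 68--92.

\bibitem[Ni]{Ni} T. Nishihara, \emph{Group actions on von Neumann algebras with compact open subgroups}, arXiv:2608.27827.

\bibitem[Ta]{Ta} M. Takesaki, \emph{Theory of Operator Algebras II}, Springer, 2003.

\bibitem[TT]{TT} M. Takesaki and N. Tatsuuma, \emph{Duality and subgroups}, Ann. of Math. (2) \textbf{93} (1971), 344--364.

\bibitem[To]{To} R. Tomatsu, \emph{A Galois correspondence for compact quantum group actions}, J. Reine Angew. Math. \textbf{633} (2009), 165--182; arXiv:0801.1233.

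\bibitem[V1]{V1} S. Vaes, \emph{The unitary implementation of a locally compact quantum group action}, J. Funct. Anal. \textbf{180} (2001), 426--480.

\bibitem[V2]{V2} S. Vaes, \emph{Strictly outer actions of groups and quantum groups}, J. Reine Angew. Math. \textbf{578} (2005), 147--184.

\end{thebibliography}

\end{document}
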